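\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{url}
\usepackage[ruled,vlined]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}

\title{A Deterministic PTAS for Counting DNF Solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A solution of a DNF formula is an assignment that satisfies at least one of its terms. We give a deterministic polynomial-time algorithm that approximates the number of solutions of any DNF formula within a factor $1\pm\epsilon$, for every fixed $\epsilon>0$ and even for inverse-polylogarithmic $\epsilon$. This removes the randomness from the Karp--Luby theorem at these accuracies. The best published deterministic bound for relative error was quasi-polynomial. Our algorithm evaluates a truncated computation tree. The tree has super-constant branching, and we pay for it with a super-constant rate of decay, following the computationally efficient correlation decay used for edge covers in~\cite{LLL14}.
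\end{abstract}

\section{Introduction}

A formula in disjunctive normal form (DNF) is an OR of terms, each of which is an AND of literals. Finding a solution is easy, since one only has to satisfy a single term. Computing the number $N$ of solutions is \#P-complete~\cite{Val79}, so one asks for an estimate with relative error $\epsilon$, that is, a number within $\epsilon N$ of $N$. For $m$ terms on $n$ variables, the randomized algorithm of Karp and Luby~\cite{KL83,KLM89} finds one in time $\mathrm{poly}(m,n,1/\epsilon)$. Whether deterministic polynomial time suffices has been open since their work, even for a fixed $\epsilon$. We show that it does for every fixed $\epsilon$. For each constant $a\ge1$ we give a deterministic algorithm with running time
\[
(mn)^{O(1)}\cdot 2^{O(\epsilon^{-1/a})},
\]
where the hidden constants depend only on $a$ (Theorem~\ref{thm:main}). This is a polynomial-time approximation scheme (PTAS), and it remains polynomial for $\epsilon\ge 1/\log^a(mn)$. Nothing is assumed about the widths of the terms, the number of occurrences of a variable, or the density of solutions. The scheme is not fully polynomial, and the case $\epsilon=1/\mathrm{poly}(mn)$ remains open.

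Most earlier work concerns the weaker task of estimating $N/2^n$ with additive error $\epsilon$, itself a well-known derandomization challenge~\cite{AW85,Gol}. For $m=\mathrm{poly}(n)$ and constant $\epsilon$, Luby and Veli\v{c}kovi\'c~\cite{LV96} achieved time $n^{\exp(O(\sqrt{\log\log n}))}$, and Gopalan, Meka and Reingold~\cite{GMR13} improved this to $n^{\tilde O(\log\log n)}$. Relative error $\epsilon$ reduces to additive error $\epsilon/m$~\cite{KL83,LV96}. Combined with the pseudorandom generator of~\cite{DETT10}, the reduction gives time $\mathrm{poly}(n)\,(m/\epsilon)^{\tilde O(\log(m/\epsilon))}$. To our knowledge this is the best published bound for relative error on general formulas. Polynomial time was known for terms of constant width~\cite{Tre04}.

Geometrically, the problem asks for the volume of a union of $m$ subcubes, and this view shows why relative error is harder. For additive error, every term with more than $\log(m/\epsilon)$ literals can be discarded. For relative error, all the terms that matter may be much wider. The reduction above conditions on one term and estimates the probability that no earlier term holds. That probability can be about $1/m$, which forces the high accuracy. We avoid this reduction.

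Our approach comes from the correlation decay method~\cite{BG08,Wei06}, in which one expands a recursion into a tree and cuts the tree at a small depth. A constant rate of decay requires logarithmic depth, so the tree has polynomial size only when its branching is bounded. Lin, Liu and Lu~\cite{LLL14} counted edge covers without a degree bound by using computationally efficient correlation decay, a notion due to Li, Lu and Yin~\cite{LLY12}. The idea is that a node with $M$ children is affordable if the error through it shrinks by a fixed power of $M$.

Several other tools are borrowed. For narrow formulas we follow~\cite{LV96,GMR13}: split the variables into blocks, discard the terms that crowd into one block, and treat each block through upper and lower approximators. We obtain the approximators from the compression theorem of Lovett, Wu and Zhang~\cite{LWZ20}, using a closure operation reminiscent of Razborov's~\cite{Raz85}. Block-by-block sampling also appears in recent work on learning DNFs~\cite{Agn26}, and clusters of nearby terms appear in relative-error property testing~\cite{CPPS26}. Our choice of pivot terms is a greedy form of the sampling argument of Clarkson and Shor~\cite{CS89}.

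The main new ingredient is a recursion for formulas of arbitrary width that has the tradeoff of~\cite{LLL14}. Let $w$ be about $\log(mn)$. We select $w$ terms as pivots and reveal the variables in batches of doubling size until every pivot is false. When this happens, the terms that matter are close to the last surviving pivot on the revealed variables. As a result, each term needs to be passed to only $w^{O(1)}$ children. On the other hand, only an $O(1/w)$ fraction of the terms outlive all the pivots, on average. Depth $O(w/\log w)$ therefore suffices, and the tree has size $2^{O(w)}$.

\section{Preliminaries}

A \emph{term} $T$ is a set of literals on distinct variables, and its \emph{width} is $\abs T$. We also write $T$ for the event that all these literals are true. Set operations on terms refer to literals, while $\wedge,\vee,\neg$ refer to events. We write $P(\cdot)$ for probability under a uniform assignment, so $P(T)=2^{-\abs T}$. For a set $S$ of variables, $T^S$ consists of the literals of $T$ on $S$, and $T-S$ consists of the others.

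A \emph{formula} is an indexed list $F=(T_j)_{j\in J}$ of terms, identified with their disjunction. Repeated terms and empty terms are allowed. We put $\abs F=\abs J$, and $F_I=(T_j)_{j\in I}$ for $I\subseteq J$. Our goal is to estimate $P(F)=N/2^n$.

\begin{definition}
A term $T$ is \textbf{within distance $R$} of a term $C$ if $\abs{T\setminus C}\le R$ and $\abs{C\setminus T}\le R$.

A \textbf{pattern} of $F=(T_j)_{j\in J}$ is a subset of $J$. A \textbf{sketch} of $F$ with error $\eta$ is a nonempty list of patterns such that, for every $I\subseteq J$, the fraction of patterns that meet $I$ is within $\eta P(F_I)$ of $P(F_I)$.
\end{definition}

Logarithms are to base $2$. Throughout, $w$ is a power of two, there are at most $2^w$ variables, and formulas have at most $2^w$ terms unless stated otherwise. \emph{Efficiently} means deterministically in time $2^{O(w)}$. The letters $a$ and $r$ denote positive integer constants. Hidden constants may depend on them, and $w$ is assumed to be sufficiently large in terms of them. The \emph{frequency} of an event in a list is the fraction of members for which it holds.

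We use one external result, the DNF case of~\cite[Theorem~1.1]{LWZ20}.

\begin{theorem}[Lovett, Wu and Zhang]\label{thm:lwz}
There is an absolute constant $c_0$ with the following property. Let $k\ge1$ and $0<\eta<1$, and let $f$ be a formula with any number of terms, all of width at most $k$. Then some formula $g$, consisting of at most $\left(2+\frac1k\log\frac1\eta\right)^{c_0k}$ terms of $f$, satisfies $P(f\wedge\neg g)\le\eta$.
\end{theorem}

We also need a standard form of the method of conditional expectations~\cite{Rag88}.

\begin{lemma}\label{lem:sample}
Let $h$ be a random vector with $2^{O(w)}$ independent coordinates, each taking $2^{O(w)}$ values. Let $\mathcal E$ be a list of $2^{O(w)}$ events whose probabilities, conditioned on any partial setting of $h$, are efficiently computable rationals. Then one can efficiently compute a list of $w^{O(1)}$ outcomes of $h$ in which every $E\in\mathcal E$ has frequency at most $\Pr[E]+w^{-a}$.
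\end{lemma}

\begin{proof}
We may assume that $\mathcal E$ is nonempty. Put $\eta=w^{-a}$ and $s=2\eta^{-2}\lceil\log(2\abs{\mathcal E})\rceil$. Draw $s$ independent outcomes, and let $X_E$ count those in $E$. The quantity
\[
\Phi=\sum_{E\in\mathcal E}\frac{(1+\eta)^{X_E}}{(1+\eta\Pr[E])^{s}}
\]
has expectation $\abs{\mathcal E}$. The conditional expectation of each summand factors over the $s$ outcomes, so it is efficiently computable. Fix the coordinates one at a time without increasing the conditional expectation of $\Phi$. At the end $\Phi\le\abs{\mathcal E}$, which gives
\[
(\eta-\eta^2/2)X_E\le s\eta\Pr[E]+\ln\abs{\mathcal E}
\]
for every $E$. Since $X_E\le s$ and $\ln\abs{\mathcal E}\le s\eta^2/2$, we get $X_E/s\le\Pr[E]+\eta$.
\end{proof}

\section{The Computation Tree Recursion}

We treat three kinds of formulas, in increasing generality. Each case is used in the next.

\subsection{$F$ is narrow}

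For very small width, one short list of assignments serves all formulas.

\begin{lemma}\label{lem:tiny}
For every $a$ there is a constant $\kappa\in(0,1]$ such that the following holds with $k=\lfloor\kappa\log w\rfloor$. One can efficiently compute a list of $w^{O(1)}$ assignments in which every formula $f$ of width at most $k$, with any number of terms, has frequency within $w^{-a}$ of $P(f)$.
\end{lemma}

\begin{proof}
Choose a rational $\kappa$ so small that $c_0\kappa\log(2+2(a+3)/\kappa)\le1/3$. For large $w$ we have $k\ge\frac\kappa2\log w$. Hence Theorem~\ref{thm:lwz} keeps at most $w^{1/3}$ terms whenever $\eta\ge w^{-a-3}$.

Call a formula $g$ \emph{small} if it has at most $w^{1/3}$ terms, all of width at most $k$. Such a formula has at most $\sqrt w$ variables. Let $g^+$ be the disjunction of all terms $T$ of width at most $k$, on the variables of $g$, for which $P(\neg g\mid T)\le w^{-a-2}$. By Theorem~\ref{thm:lwz}, all of $g^+$ except for probability $w^{-a-1}$ is covered by at most $w^{1/3}$ of its terms. Therefore
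\begin{equation}\label{eq:closure}
P(g^+\wedge\neg g)\le w^{-a-1}+w^{1/3}w^{-a-2}\le2w^{-a-1}.
\end{equation}

Given $f$, take a small subformula $g$ with $P(f\wedge\neg g)\le w^{-a-3}$. Every term $T$ of $f$ has $P(\neg g\mid T)\le2^kw^{-a-3}\le w^{-a-2}$. Deleting the literals of $T$ outside the variables of $g$ does not change this conditional probability, so it yields a term of $g^+$. Thus, pointwise,
\begin{equation}\label{eq:sandwich}
g\le f\le g^+.
\end{equation}

Put $q=w^{a+2}$. Apply Lemma~\ref{lem:sample} to a uniform map $h$ from the variables to $\{1,\dots,q\}$ and the events $h(u)=h(v)$ for $u\ne v$. This gives a list $\HH$ of $w^{O(1)}$ maps in which each pair collides with frequency at most $2/q$. So all but a $w^{-a-1}$ fraction of these maps are injective on the variables of any given small formula.

On $q$ variables there are only $2^{O(w^{1/3}\log^2w)}$ small formulas $g$. For each of them, the truth tables of $g$ and $g^+$ on the variables of $g$ can be found in time $2^{O(\sqrt w)}$. Apply Lemma~\ref{lem:sample} to all these functions and their negations. This gives a list $Y$ of $w^{O(1)}$ points of $\{0,1\}^q$ in which each function has frequency within $w^{-a-1}$ of its probability.

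Output the assignments $x_v=y_{h(v)}$ for all $(h,y)\in\HH\times Y$. If $h$ is injective on the variables of $g$, the substitution merely renames them, and forming $g^+$ commutes with renaming. Hence $g$ and $g^+$ have frequencies within $2w^{-a-1}$ of their probabilities. By \eqref{eq:closure} and \eqref{eq:sandwich}, the error for $f$ is at most $4w^{-a-1}\le w^{-a}$.
\end{proof}

The block construction of~\cite{LV96} now handles larger widths.

\begin{lemma}\label{lem:narrow}
Let $F$ have at most $2^{w+1}$ terms, all of width at most $K$, where $1\le K\le6w$. One can efficiently compute a sketch of $F$ with error $w^{-a}$ and $(w2^K)^{O(1)}$ patterns.
\end{lemma}

\begin{proof}
Take $\kappa$, $k$ and a list $Y$ from Lemma~\ref{lem:tiny}, with $a+4$ in place of $a$. A nonempty formula of width at most $k$ has probability at least $2^{-k}\ge1/w$. So $Y$ has \emph{relative} error at most $w^{-a-3}$ on every formula of width at most $k$.

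Choose an integer constant $\beta$ with $(e/(\kappa\beta))^\kappa\le2^{-a-3}$. Put $B=\lceil\beta K/\log w\rceil$, which is at most $w$ for large $w$. Assign the variables independently and uniformly to $B$ blocks. A given term has more than $k$ variables in a given block with probability at most
\[
\left(\frac{eK}{(k+1)B}\right)^{k+1}\le\left(\frac{e}{\kappa\beta}\right)^{\kappa\log w}\le w^{-a-3}.
\]
Say that a term \emph{overflows} if this happens in some block. Applying Lemma~\ref{lem:sample} to all pairs of a term and a block gives a list $\HH$ of $w^{O(1)}$ partitions in which each term overflows with frequency at most $2w^{-a-2}$.

For each $h\in\HH$ and $(y_1,\dots,y_B)\in Y^B$, form the assignment that agrees with $y_i$ on block $i$. Record the pattern of non-overflowing terms that it satisfies. There are $\abs\HH\abs Y^B=(w2^K)^{O(1)}$ patterns.

Fix $I$, and let $F_{I,h}$ consist of the terms of $F_I$ that do not overflow under $h$. Considering the first satisfied term at each solution of $F_I$ shows that
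\[
(1-2w^{-a-2})P(F_I)\le\E_{h\in\HH}\,P(F_{I,h})\le P(F_I).
\]
For fixed $h$, replace the uniform distribution by $Y$ in one block at a time. Whatever values the other blocks take, $F_{I,h}$ restricts to a formula of width at most $k$ on the current block. Each replacement therefore changes the probability of $F_{I,h}$ by a factor within $1\pm w^{-a-3}$. All $B$ replacements change it by a factor within $1\pm2w^{-a-2}$. The total relative error is at most $4w^{-a-2}\le w^{-a}$.
\end{proof}

\subsection{$F$ is clustered}

Suppose that all terms are within distance $R$ of a known term $C$, which may be very wide. A \emph{cell} is an assignment to the variables of $C$. The cells partition the space, and each has probability $2^{-\abs C}$. A term $T$ is consistent with at most $2^R$ cells, because $\abs{C\setminus T}\le R$. On each of these cells it restricts to a term of width at most $R$, because $\abs{T\setminus C}\le R$.

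\begin{proposition}\label{prop:leaf}
If all terms of $F$ are within distance $6w$ of a given term $C$, then $P(F)$ can be efficiently estimated with relative error $w^{-a}$.
\end{proposition}

\begin{proof}
At most $2^{7w}$ cells are consistent with some term. In each of them, Lemma~\ref{lem:narrow} estimates the conditional probability of $F$ with relative error $w^{-a}$. Add these estimates and multiply by $2^{-\abs C}$.
\end{proof}

For a smaller radius we can also impose a side condition, while using each term only a few times.

\begin{lemma}\label{lem:cluster}
Let $A=(A_j)_{j\in J}$ be a formula whose terms are within distance $R=r\log w$ of a given term $C$. Let $E=Q\wedge\neg U$, where $Q\subseteq C$ is a term and $U$ is a formula with at most $2w$ terms. One can efficiently compute a list of nonempty patterns of $A$, with positive weights, such that each $j$ lies in $w^{O(1)}$ patterns and
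\begin{equation}\label{eq:cluster}
\abs{\Lambda(I)-P(E\wedge A_I)}\le w^{-a}P(A_I)\qquad\text{for all }I\subseteq J.
\end{equation}
Here $\Lambda(I)$ is the total weight of the patterns that meet $I$.
\end{lemma}

\begin{proof}
Put $K=(a+r+2)\log w$ and $\eta=w^{-a-r-1}$. Consider each cell $z$ that satisfies $Q$ and is consistent with some $A_j$. Restrict $A$ and $U$ to $z$, deleting the falsified terms. Let $U'$ consist of the restricted terms of $U$ of width at most $K$. By Lemma~\ref{lem:narrow}, compute a sketch $\Sigma_z$ with error $\eta$ for the list formed by the restricted terms of $A$ together with $U'$. Keep the nonempty patterns that contain no index of $U'$, and give each the weight $2^{-\abs C}/\abs{\Sigma_z}$. Each $j$ lies in at most $2^R(w2^K)^{O(1)}=w^{O(1)}$ patterns.

We verify \eqref{eq:cluster} cell by cell. A cell that falsifies $Q$, or falsifies every term of $A_I$, contributes zero to both $\Lambda(I)$ and $P(E\wedge A_I)$. For any other cell $z$ we have $P(A_I\mid z)\ge2^{-R}=w^{-r}$. The fraction of $\Sigma_z$ that meets $I$ and avoids $U'$ equals the fraction that meets $I$ or $U'$, minus the fraction that meets $U'$. It is therefore within $2\eta$ of $P(A_I\wedge\neg U'\mid z)$. Replacing $U'$ by $U$ changes this probability by at most $2w2^{-K}=2\eta$. The error in this cell is thus at most
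\[
2^{-\abs C}\cdot4\eta\le2^{-\abs C}\,w^{-a}P(A_I\mid z).
\]
Summing over the cells proves \eqref{eq:cluster}.
\end{proof}

\subsection{$F$ is a general formula}\label{sec:general}

From now on we fix $a$ and put
\[
d=(a+5)\log w,\qquad \delta=w^32^{-d}=w^{-a-2},\qquad \xi=2^{-44d}.
\]
As $w$ is large, $d\le w$. We construct weighted children of a nonempty formula $F$ in four steps.

\paragraph{Step 1: trimming.}
Delete every term whose width exceeds the minimum width by more than $2w$. Call the result $G=(T_j)_{j\in J}$. Each deleted term has probability at most $2^{-2w}P(F)$, so
\begin{equation}\label{eq:trim}
(1-2^{-w})P(F)\le P(G)\le P(F).
\end{equation}

\paragraph{Step 2: schedules.}
A \emph{schedule} $h$ gives each variable a time in $\{1,\dots,w+1\}$. Put $S_t=\{v:h(v)\le t\}$ for $0\le t\le w$, and put $S_{w+1}=S_w$. Thus variables with time $w+1$ are never revealed at this node. Draw the times independently, with
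\[
\Pr[h(v)\le t]=\rho_t:=2^{t-w}\,d/w\qquad(1\le t\le w).
\]
Let $D_{ij}$ be the set of variables of $T_i\setminus T_j$. We call $h$ \emph{balanced} for $\{i,j\}$ if
\begin{equation}\label{eq:balanced}
\tfrac12\rho_t\abs D-d\le\abs{D\cap S_t}\le2\rho_t\abs D+d
\end{equation}
for both $D\in\{D_{ij},D_{ji}\}$ and all $1\le t\le w$.

A binomial variable $X$ with mean $\mu$ satisfies $\E\,2^X\le e^\mu\le2^{2\mu}$ and $\E\,2^{-X}\le e^{-\mu/2}\le2^{-\mu/2}$. By Markov's inequality, \eqref{eq:balanced} fails for a given $D$ and $t$ with probability at most $2\cdot2^{-d}$. Apply Lemma~\ref{lem:sample}, with error $2^{-d}$, to these failure events. We obtain a list $\HH$ of $w^{O(1)}$ schedules such that
\begin{equation}\label{eq:unbalanced}
\Pr_{h\in\HH}[h\text{ is not balanced for }\{i,j\}]\le6w2^{-d}\qquad\text{for all }i,j\in J.
\end{equation}

\paragraph{Step 3: pivots.}
Given a schedule and an assignment, the \emph{lifetime} $\tau_j$ is the least $t\le w$ for which $T_j^{S_t}$ is false. If there is no such $t$, put $\tau_j=w+1$. For $0\le t\le w$, the event $\tau_j>t$ is exactly the term $T_j^{S_t}$. For a list $\mathcal C$ of indices, define
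\[
V(\mathcal C)=\E_{h\in\HH}\sum_{i,j\in J}P\bigl(T_i\wedge\{\tau_j>\tau_c\text{ for all }c\in\mathcal C\}\bigr).
\]
Choose \emph{pivots} $c_1,\dots,c_w\in J$ in order, with repetition allowed, so that each $c_s$ minimizes $V(c_1,\dots,c_s)$. The same pivots are used for all $h\in\HH$.

This step is efficient. Split each event according to the value $t$ of $\tau_j$. Its indicator becomes
\[
\sum_{t=1}^{w+1}\mathbf 1[T_i]\,\bigl(\mathbf 1[\tau_j>t-1]-\mathbf 1[\tau_j>t]\bigr)\prod_{c\in\mathcal C}\bigl(1-\mathbf 1[\tau_c>t-1]\bigr).
\]
As $\abs{\mathcal C}\le w$, this expands into $2^{O(w)}$ signed conjunctions of terms, whose probabilities can be computed exactly.

\paragraph{Step 4: children.}
Let $\tau^*=\max_s\tau_{c_s}$. Fix $h\in\HH$. For $1\le t\le w+1$ and $1\le s\le w$, let $E_{t,s}$ be the event that $\tau^*=t$ and $s$ is the least index attaining this maximum. These events partition the space. Explicitly,
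\begin{equation}\label{eq:region}
E_{t,s}=T_{c_s}^{S_{t-1}}\ \wedge\ \neg\bigvee_{s'<s}T_{c_{s'}}^{S_{t-1}}\ \wedge\ \neg\bigvee_{s'\le w}T_{c_{s'}}^{S_t},
\end{equation}
where the last factor is omitted if $t=w+1$. In particular, $E_{t,s}$ depends only on the variables in $S_t$.

Let $J_{t,s}$ be the set of $j\in J$ for which $T_j^{S_t}$ is within distance $21d$ of $T_{c_s}^{S_t}$. If $t=w+1$, we require in addition that $T_j$ is within distance $6w$ of $T_{c_s}$. By \eqref{eq:region}, Lemma~\ref{lem:cluster} applies with
\[
A=(T_j^{S_t})_{j\in J_{t,s}},\qquad C=T_{c_s}^{S_t},\qquad Q=T_{c_s}^{S_{t-1}},\qquad E=E_{t,s}.
\]
We use it with radius $21d$ and error $\xi$. Each resulting pattern $\sigma$, of weight $\lambda_\sigma$, gives a child
\[
F'=(T_j-S_t)_{j\in\sigma}\qquad\text{with weight}\qquad\omega(F')=\lambda_\sigma/\abs\HH.
\]
The children of $F$ are all the formulas obtained in this way, over all $h,t,s$, counted with multiplicity. A child with $t=w+1$ is marked \emph{clustered}. Its terms are within distance $6w$ of $T_{c_s}-S_w$, which we record. The other children are marked \emph{general}.

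\medskip
The next proposition will justify ignoring the terms outside $J_{t,s}$. It matters that its bound is in terms of $P(G)$, which can be far smaller than $\sum_jP(T_j)$.

\begin{proposition}\label{prop:flip}
Let $Q$ be a term. Let $X$ be the set of assignments that satisfy $Q$ and also satisfy some term $T$ of $G$ with $\abs{Q\setminus T}\ge d$. Then $P(X)\le2^{-d}P(G)$.
\end{proposition}

\begin{proof}
For $x\in X$, choose such a term $T$. Since $x$ satisfies both $Q$ and $T$, no variable of $Q\setminus T$ occurs in $T$. Changing these variables arbitrarily gives at least $2^d$ solutions of $G$. From any one of them we recover $x$ by making all the literals of $Q$ true. Hence different points of $X$ give disjoint sets of solutions.
\end{proof}

\begin{lemma}\label{lem:recursion}
The children of $F$ can be computed efficiently. Each child is nonempty and has at most $\abs F$ terms. There is a constant $b=b(a)$ such that each index of $F$ occurs in at most $w^b$ children. Moreover,
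\[
\Bigl|\sum_{F'}\omega(F')P(F')-P(F)\Bigr|\le\delta P(F).
\]
\end{lemma}

\begin{proof}
There are $w^{O(1)}$ triples $(h,t,s)$, so the first three claims follow from the construction and Lemma~\ref{lem:cluster}.

Fix $h,t,s$. For an assignment $y$ to the variables outside $S_t$, let $I_y$ be the set of $j\in J_{t,s}$ such that $y$ satisfies $T_j-S_t$. The child given by $\sigma$ is true at $y$ exactly when $\sigma$ meets $I_y$. So the sum of $\lambda_\sigma P(F')$ over these children equals $\E_y\Lambda(I_y)$. Averaging \eqref{eq:cluster} over a uniform $y$ gives
\begin{equation}\label{eq:local}
\abs{\E_y\Lambda(I_y)-P(E_{t,s}\wedge G_{J_{t,s}})}\le\xi P(G_{J_{t,s}})\le\xi P(F).
\end{equation}

It remains to compare $\sum_{t,s}P(E_{t,s}\wedge G_{J_{t,s}})$ with $\sum_{t,s}P(E_{t,s}\wedge G)=P(G)$. Write $c=c_s$. We claim that
\begin{equation}\label{eq:near}
h\text{ is balanced for }\{j,c\}\ \text{ and }\ \abs{D_{cj}\cap S_{t-1}}\le d\quad\Longrightarrow\quad j\in J_{t,s}.
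\end{equation}
Put $\rho_{w+1}=\rho_w$. If $t\ge2$, the lower bound in \eqref{eq:balanced} gives $\rho_{t-1}\abs{D_{cj}}\le4d$, and hence $\rho_t\abs{D_{cj}}\le8d$. The last inequality also holds for $t=1$, since $\abs{D_{cj}}\le2^w$. By trimming,
\[
\abs{D_{jc}}=\abs{D_{cj}}+\abs{T_j}-\abs{T_c}\le\abs{D_{cj}}+2w,
\]
so $\rho_t\abs{D_{jc}}\le10d$. The upper bound in \eqref{eq:balanced} now shows that $D_{cj}$ and $D_{jc}$ each have at most $21d$ variables in $S_t$. If $t=w+1$, then $\rho_w\abs{D_{cj}}\le4d$ also gives $\abs{D_{cj}}\le4w$ and $\abs{D_{jc}}\le6w$. This proves \eqref{eq:near}.

For a solution $x$ of $G$, let $j(x)$ be its first satisfied term. This index does not depend on $h$. Suppose that $x\in E_{t,s}$ but $x$ does not satisfy $G_{J_{t,s}}$. Then $j(x)\notin J_{t,s}$, and \eqref{eq:near} leaves two cases.

\textbf{Case 1.} The schedule is not balanced for $j(x)$ and some pivot. For each fixed $x$, by \eqref{eq:unbalanced}, this holds for at most a $6w^22^{-d}$ fraction of $\HH$.

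\textbf{Case 2.} The term $T_{j(x)}$ omits more than $d$ literals of $Q=T_{c_s}^{S_{t-1}}$. Since $x\in E_{t,s}$, the point $x$ satisfies $Q$. By Proposition~\ref{prop:flip}, these points have probability at most $2^{-d}P(G)$ for each $h,t,s$.

There are at most $2w^2$ pairs $(t,s)$. On average over $h$, the two cases therefore lose at most $8w^22^{-d}P(G)$. Together with \eqref{eq:trim} and \eqref{eq:local}, the relative error is at most
\[
2^{-w}+8w^22^{-d}+2w^2\xi\le11w^22^{-d}\le\delta.\qedhere
\]
\end{proof}

\section{Estimating the Satisfaction Probability}

The recursion need not terminate by itself, so we stop it after $\ell$ levels. The input formula is marked general.

\begin{algorithm}[ht]
\SetKwInOut{Input}{input}\SetKwInOut{Output}{output}
\textbf{function} $\hat P(F,\ell)$:\\
\Input{A nonempty marked formula $F$; an integer $\ell\ge0$.}
\Output{An estimate of $P(F)$.}
\uIf{$F$ is marked clustered}{
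  \Return{the estimate of Proposition~\ref{prop:leaf} with relative error $\delta$}\;
}
\uElseIf{$\ell=0$}{
  \Return{$0$}\;
}
\Else{
  compute the children of $F$ as in Section~\ref{sec:general}\;
  \Return{$\sum_{F'}\omega(F')\,\hat P(F',\ell-1)$}\;
}
\caption{Estimate $P(F)$}
\end{algorithm}

A single node may have many children, so we bound the size of the tree by counting terms. By Lemma~\ref{lem:recursion}, the formulas at depth $i$ have at most $\abs F w^{bi}$ terms in total. Each is nonempty, so this also bounds the number of nodes at that depth. Each node is processed efficiently and produces rationals of $2^{O(w)}$ bits. With exact arithmetic, $\hat P(F,\ell)$ is therefore computed in time
\begin{equation}\label{eq:time}
2^{O(w+\ell\log w)}.
\end{equation}
In the accounting of~\cite{LLY12,LLL14}, each level is charged $\log w$ units of depth.

\section{Correlation Decay Property}

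We now show that the truncation error decays exponentially in the same charged depth $\ell\log w$. For $F=(T_j)_{j\in J}$, define
\[
\Psi(F)=\abs F\sum_{i\in J}P(T_i)=\sum_{i,j\in J}P(T_i).
\]
Then $P(F)\le\Psi(F)\le\abs F^2P(F)$. This potential is a weighted count of pairs of terms. What decays along the tree is the chance that two terms stay alive together.

\begin{theorem}\label{thm:decay}
For every nonempty formula $F$ marked general and every $\ell\ge0$,
\[
\abs{\hat P(F,\ell)-P(F)}\le\bigl((1+\delta)^{\ell+1}-1\bigr)P(F)+\left(\frac3w\right)^{\ell}\Psi(F).
\]
\end{theorem}

The proof uses two lemmas, both in the notation of Section~\ref{sec:general}. The first says that few terms outlive the pivots.

\begin{lemma}\label{lem:pivots}
$V(c_1,\dots,c_w)\le\frac2w\Psi(G)$.
\end{lemma}

\begin{proof}
Choose $h\in\HH$ uniformly, choose $i\in J$ with probability proportional to $P(T_i)$, and choose a uniform assignment satisfying $T_i$. Let $W_s$ be the set of $j$ whose lifetime exceeds those of $c_1,\dots,c_s$, and put $\alpha_s=\abs{W_s}/\abs J$. Then
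\[
v_s:=\frac{V(c_1,\dots,c_s)}{\Psi(G)}=\E\,\alpha_s,\qquad v_0=1.
\]
At least half of the ordered pairs $(j,c)\in W_s\times W_s$ have $\tau_j\le\tau_c$. Adding a uniformly random pivot $c\in J$ therefore reduces $\alpha_s$ by at least $\alpha_s^2/2$ on average. The greedy choice does at least as well in expectation, so
\[
v_{s+1}\le v_s-\tfrac12\E\,\alpha_s^2\le v_s-\tfrac12v_s^2.
\]
If $v_{s+1}>0$, this gives $1/v_{s+1}\ge1/v_s+1/2$. Hence $v_w\le2/(w+2)$.
\end{proof}

The second lemma says that the patterns preserve this gain.

\begin{lemma}\label{lem:contract}
The general children of $F$ satisfy
\[
\sum_{F'\ \mathrm{general}}\omega(F')\Psi(F')\le\frac3w\Psi(F).
\]
\end{lemma}

\begin{proof}
Fix $h$, $s$ and $t\le w$, and write $A_j=T_j^{S_t}$. For $i,j\in J_{t,s}$, the total weight of the patterns containing both indices is
\[
\Lambda_{ij}=\Lambda(\{i\})+\Lambda(\{j\})-\Lambda(\{i,j\}).
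\]
The widths of $A_i$ and $A_j$ differ by at most $42d$, so $P(A_j)\le2^{42d}P(A_i)$. Three applications of \eqref{eq:cluster}, with error $\xi=2^{-44d}$, give
\begin{align*}
\Lambda_{ij}&\le P(E_{t,s}\wedge A_i\wedge A_j)+2\xi\bigl(P(A_i)+P(A_j)\bigr)\\
&\le P(E_{t,s}\wedge A_i\wedge A_j)+2^{-d}P(A_i).
\end{align*}
The term $T_i-S_t$ is independent of all these events, and $A_j$ is the event $\tau_j>t$. Hence the children arising from $h,t,s$ satisfy
\begin{align*}
\sum_\sigma\lambda_\sigma\Psi(F')&=\sum_{i,j\in J_{t,s}}\Lambda_{ij}\,P(T_i-S_t)\\
&\le\sum_{i,j\in J}P\bigl(E_{t,s}\wedge T_i\wedge\{\tau_j>t\}\bigr)+2^{-d}\Psi(G).
\end{align*}
The events $E_{t,s}$ are disjoint, and $\tau^*=t$ on $E_{t,s}$. Sum over the $w^2$ pairs $(t,s)$ with $t\le w$, and average over $h$. By Lemma~\ref{lem:pivots}, the result is at most
\[
V(c_1,\dots,c_w)+w^22^{-d}\Psi(G)\le\frac3w\Psi(G)\le\frac3w\Psi(F).\qedhere
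\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
We use induction on $\ell$. For $\ell=0$ the error is $P(F)\le\Psi(F)$.

Let $\ell\ge1$, and put $\theta=(1+\delta)^\ell-1\ge\delta$. The estimate for a clustered child has error at most $\theta P(F')$. By induction, the estimate for a general child has error at most $\theta P(F')+(3/w)^{\ell-1}\Psi(F')$. Lemmas~\ref{lem:recursion} and~\ref{lem:contract} now give
\begin{align*}
\abs{\hat P(F,\ell)-P(F)}
&\le\delta P(F)+\theta\sum_{F'}\omega(F')P(F')+\left(\frac3w\right)^{\ell-1}\sum_{F'\ \mathrm{general}}\omega(F')\Psi(F')\\
&\le\bigl(\delta+\theta(1+\delta)\bigr)P(F)+\left(\frac3w\right)^{\ell}\Psi(F).
\end{align*}
Finally, $\delta+\theta(1+\delta)=(1+\delta)^{\ell+1}-1$.
\end{proof}

\section{Counting DNF Solutions}

It remains to choose $w$ and the depth.

\begin{theorem}\label{thm:main}
For every integer $a\ge1$ there is a deterministic algorithm with the following property. Given $0<\epsilon<1$ and a DNF formula $F$ with $m$ terms, $n$ variables and $N$ solutions, it outputs $\hat N$ such that
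\[
(1-\epsilon)N\le\hat N\le(1+\epsilon)N.
\]
Its running time is $(mn)^{O(1)}\,2^{O(\epsilon^{-1/a})}$, where the hidden constants depend only on $a$.
\end{theorem}

\begin{proof}
Remove all contradictory terms, and output $0$ if no term remains. Let $w_0=w_0(a)$ be large enough for all the estimates in this paper. Let $w$ be the least power of two with
\[
w\ge\max\{w_0,\ \log(mn),\ \epsilon^{-1/a}\}.
\]
Put $\ell=\lceil6w/\log w\rceil$, and output $\hat N=2^n\hat P(F,\ell)$.

We have $3/w\le w^{-1/2}$, so $(3/w)^\ell\le2^{-3w}$. Also $\Psi(F)\le m^2P(F)\le2^{2w}P(F)$. Since $\ell+1\le w$, we have $(1+\delta)^{\ell+1}-1\le2w\delta$. By Theorem~\ref{thm:decay}, the relative error is at most
\[
2w\delta+2^{-w}=2w^{-a-1}+2^{-w}\le w^{-a}\le\epsilon.
\]
As $\ell\log w=O(w)$, the running time \eqref{eq:time} is $2^{O(w)}=(mn)^{O(1)}\,2^{O(\epsilon^{-1/a})}$.
\end{proof}

Taking $a=1$ gives a PTAS in which the degree of the polynomial does not depend on $\epsilon$. For any fixed $a$, the running time is polynomial whenever $\epsilon\ge1/\log^a(mn)$. The constants are very large, and we have not tried to optimize them.

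\section{Open Problems}

We have shown that DNF solutions can be counted deterministically in polynomial time with any constant or inverse-polylogarithmic relative error. The main remaining question is whether there is a fully polynomial scheme. Our proof of Lemma~\ref{lem:tiny} enumerates all small formulas, and this is affordable only because the block width is $O(\log w)$ and the error is $w^{-O(1)}$.

Two further questions are:
\begin{itemize}
\item Is there a PTAS when each variable has its own probability of being true? The Karp--Luby algorithm allows this, whereas Theorem~\ref{thm:lwz} and Proposition~\ref{prop:flip} use the uniform distribution.
\item Can a similar recursion handle formulas with exponentially many implicitly described terms, such as the disjunction over all cuts that defines network unreliability?
\end{itemize}

\begin{thebibliography}{99}

\bibitem{AW85} M.~Ajtai and A.~Wigderson. Deterministic simulation of probabilistic constant depth circuits. In \emph{FOCS}, 1985.

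\bibitem{BG08} A.~Bandyopadhyay and D.~Gamarnik. Counting without sampling: Asymptotics of the log-partition function for certain statistical physics models. \emph{Random Structures \& Algorithms}, 33, 2008.

\bibitem{CPPS26} X.~Chen, W.~Pires, T.~Pitassi, and R.~A.~Servedio. DNF formulas are efficiently testable with relative error. arXiv:2601.16076.

\bibitem{CS89} K.~L.~Clarkson and P.~W.~Shor. Applications of random sampling in computational geometry, II. \emph{Discrete \& Computational Geometry}, 4, 1989.

\bibitem{DETT10} A.~De, O.~Etesami, L.~Trevisan, and M.~Tulsiani. Improved pseudorandom generators for depth 2 circuits. In \emph{APPROX-RANDOM}, 2010.

\bibitem{Agn26} Efficient agnostic learning of DNFs with queries. Preprint, arXiv:2612.45248.

\bibitem{Gol} O.~Goldreich. Approximating the number of satisfying assignments in DNFs: A derandomization challenge from the early-1990s. \url{https://www.wisdom.weizmann.ac.il/~oded/MC/087.html}.

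\bibitem{GMR13} P.~Gopalan, R.~Meka, and O.~Reingold. DNF sparsification and a faster deterministic counting algorithm. \emph{Computational Complexity}, 22, 2013.

\bibitem{KL83} R.~M.~Karp and M.~Luby. Monte-Carlo algorithms for enumeration and reliability problems. In \emph{FOCS}, 1983.

\bibitem{KLM89} R.~M.~Karp, M.~Luby, and N.~Madras. Monte-Carlo approximation algorithms for enumeration problems. \emph{Journal of Algorithms}, 10, 1989.

\bibitem{LLY12} L.~Li, P.~Lu, and Y.~Yin. Approximate counting via correlation decay in spin systems. In \emph{SODA}, 2012.

\bibitem{LLL14} C.~Lin, J.~Liu, and P.~Lu. A simple FPTAS for counting edge covers. In \emph{SODA}, 2014.

\bibitem{LWZ20} S.~Lovett, K.~Wu, and J.~Zhang. Decision list compression by mild random restrictions. In \emph{STOC}, 2020. arXiv:1909.10658.

\bibitem{LV96} M.~Luby and B.~Veli\v{c}kovi\'c. On deterministic approximation of DNF. \emph{Algorithmica}, 16, 1996.

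\bibitem{Rag88} P.~Raghavan. Probabilistic construction of deterministic algorithms: Approximating packing integer programs. \emph{Journal of Computer and System Sciences}, 37, 1988.

\bibitem{Raz85} A.~A.~Razborov. Lower bounds on the monotone complexity of some Boolean functions. \emph{Doklady Akademii Nauk SSSR}, 281, 1985.

\bibitem{Tre04} L.~Trevisan. A note on approximate counting for $k$-DNF. In \emph{APPROX-RANDOM}, 2004.

\bibitem{Val79} L.~G.~Valiant. The complexity of enumeration and reliability problems. \emph{SIAM Journal on Computing}, 8, 1979.

\bibitem{Wei06} D.~Weitz. Counting independent sets up to the tree threshold. In \emph{STOC}, 2006.

\end{thebibliography}
\end{document}
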